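\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\R}{\mathbb R}

\title{An optimal bound on the layout area of planar graphs, and its consequences for graphs with a given crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $n$-vertex planar graph of maximum degree at most $4$ has an orthogonal grid drawing, with crossings allowed, of area $O(n\log n)$. This improves the $O(n\log^2 n)$ bound of Leiserson and Valiant, matches a lower bound of Leighton, and answers a question of Bhatt and Leighton from 1984. More generally, we show that the crossing number of a graph of maximum degree at most $4$ determines its layout area up to a single logarithmic factor, which is best possible.

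We cut a drawing into regions with few vertices and short boundaries, and redraw the edges along this subdivision. The regions are put back together by an optimal transport map, which wastes no area.
\end{abstract}

\section{Introduction}\label{sec:intro}

All graphs in this paper are finite and simple, and logarithms are binary.

Let $G$ be an $n$-vertex graph of maximum degree at most $4$. A \textit{layout} of $G$ sends the vertices to distinct points of $\mathbb Z^2$ and the edges to paths of the integer grid. No path may visit a vertex other than its ends, and two paths may meet only at a common end or at a point which one traverses horizontally and the other vertically. The \textit{layout area} $\area(G)$ is the least number of grid points in an axis-parallel rectangle that contains a layout of $G$. This is Thompson's model of a VLSI circuit~\cite{Thompson}, and layouts are also known as orthogonal grid drawings. Crossings are permitted even if $G$ is planar; forbidding them can force the area to be quadratic~\cite{Valiant}. Since vertices and crossings occupy distinct grid points, $\area(G)\geq n+\crn(G)$, where $\crn(G)$ is the crossing number of $G$.

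In 1980 and 1981, Leiserson~\cite{Leiserson} and Valiant~\cite{Valiant} independently found a divide-and-conquer method that turns separator theorems into layouts. It gives linear area for trees, but loses two logarithmic factors for planar graphs. Leighton~\cite{Leighton} showed that one of these factors is needed for a planar graph called the tree of meshes. Their results can be summarized as follows.

\begin{theorem}[\cite{Leiserson,Valiant,Leighton}]\label{thm:old}
Every $n$-vertex planar graph of maximum degree at most $4$ has layout area $O(n\log^2 n)$, and there are such graphs with layout area $\Omega(n\log n)$.
\end{theorem}

Leighton also proved that the mesh of trees, a non-planar graph with separators of size $O(\sqrt n)$, requires area $\Omega(n\log^2n)$. Hence, the upper bound cannot be improved using only the sizes of separators. Bhatt and Leighton~\cite{BL} asked for the true order of growth in Theorem~\ref{thm:old} and, to our knowledge, neither bound has been improved since. We show that the lower bound is the truth.

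\begin{theorem}\label{thm:main}
Every planar graph $G$ with $n\geq2$ vertices and maximum degree at most $4$ satisfies
\[\area(G)=O(n\log n).\]
Moreover, whenever $\sqrt n\leq h\leq\sqrt{n\log n}$, there is a layout of $G$ of height $O(h)$ and width $O(n\log n/h)$.
\end{theorem}

For graphs that need not be planar, write $N=n+\crn(G)$. The bound $\area(G)=O(N\log^2(2+n^2/N))$ from~\cite{BL} is the link between area and crossings behind the approximation algorithms for VLSI layout (see~\cite{EGS}). Here too, the square can be removed.

\begin{theorem}\label{thm:general}
Let $G$ be an $n$-vertex graph of maximum degree at most $4$ and let $N=n+\crn(G)$. Then
\[N\leq\area(G)\leq C N\log\left(2+\frac{n^2}{N}\right),\]
where $C$ is an absolute constant.
\end{theorem}

The upper bound is attained, up to the constant, by the tree of meshes and by the mesh of trees, whose crossing number is $\Theta(n\log n)$~\cite{Leighton}. Wood and Telle~\cite{WT} proved that graphs of bounded degree which exclude a fixed minor have linear crossing number, so we also obtain the following.

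\begin{corollary}
For every graph $H$, the $n$-vertex graphs of maximum degree at most $4$ with no $H$-minor have layout area $O_H(n\log n)$.
\end{corollary}

Our argument resembles the method that Sol\'e-Pi~\cite{SP} used to compare the crossing numbers of dense graphs. He cuts a drawing into regions that contain few vertices and are entered by few edges, sums the cost of the cuts level by level using the Cauchy--Schwarz inequality, and then uses the subdivision as a blueprint for a new drawing. We subdivide and redraw at all scales simultaneously, with two new ingredients. First, our subdivision comes from a circle packing and a randomly placed quadtree. It exposes ranges of scales over which the graph is no denser than a square grid. Second, we pass through such a range in a single step: an optimal transport map gives each region a convex cell of exactly the area it needs, and opens channels for the blueprint between the cells.

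In the classical argument, each of $O(\log n)$ levels adds $O(\sqrt n)$ to the side of the layout. In ours, level $i$ adds $O(\sqrt{u_i})$, where $\sum_iu_i=O(n)$.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} contains a continuous version of layouts and the geometric tools that we need. Theorem~\ref{thm:main} is proved in Section~\ref{sec:planar}, and Theorem~\ref{thm:general} is deduced in Section~\ref{sec:crossings}. Section~\ref{sec:open} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

All implicit constants are absolute. A \textit{convex body} is a compact convex set $K\subset\R^2$ of positive area $|K|$, and $K^r$ denotes the set of points at distance at most $r$ from $K$. A \textit{unit disc} is a closed disc of radius $1$. A \textit{boundary edge} of a vertex set $A$ is an edge with exactly one end in $A$.

\subsection{Wirings}

A \textit{wiring} of $G$ assigns a point $p_v$ to each vertex $v$, and to each edge $e=uv$ a path-connected set $W_e$, its \textit{wire}, which contains $p_u$ and $p_v$. Points may coincide and wires may overlap. The \textit{congestion} is the largest number of wires that meet a unit disc. The following fact is standard.

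\begin{lemma}\label{lem:wiring}
Let $q,w,h\geq1$. If an $n$-vertex graph of maximum degree at most $4$ has a wiring of congestion at most $q$ inside a $w\times h$ rectangle, then it has a layout of width $O(qw+\sqrt n)$ and height $O(qh+\sqrt n)$.
\end{lemma}

\begin{proof}
Isolated vertices can be added at the end, so we assume there are none. Cover the rectangle with a grid of closed unit squares, called cells, and assign each vertex $v$ to a cell containing $p_v$. For each edge $e$, choose a sequence of distinct cells that meet $W_e$ and lead from the cell of one end to the cell of the other, with consecutive cells sharing a side. Every cell is used by at most $q$ edges and holds at most $2q$ vertices.

Replace each cell by a block of $O(q)\times O(q)$ grid points, and split its rows and its columns into four bands each. An edge that passes through a vertical side receives a private row in the two adjoining blocks. This row is taken from the first or the second band, according to the parity of the horizontal position of the side. Horizontal sides are treated in the same way, using columns. A vertex receives three consecutive rows and three consecutive columns from the third bands and is placed at their center. Each edge at this vertex takes one step to a different neighboring grid point, and receives the outer row or column through that point.

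An edge now owns two lines in each block that it uses. If they are perpendicular, it turns where they meet. Otherwise, it connects them along a private line from a fourth band. No owned line contains a vertex or has two owners, so this is a layout.
\end{proof}

\subsection{Circle packings and maximal functions}

We use Koebe's theorem~\cite{Koebe}, whose relevance to planar separators was discovered by Miller, Teng, Thurston and Vavasis~\cite{MTTV}.

\begin{theorem}\label{thm:koebe}
For every planar graph there are closed discs $D_v$, one for each vertex, which have disjoint interiors and are such that $D_u$ and $D_v$ touch whenever $uv$ is an edge.
\end{theorem}

For a function $g$ on the plane, let $Mg(x)$ be the supremum of the averages of $|g|$ over all discs containing $x$. The Hardy--Littlewood theorem states that $\|Mg\|_2=O(\|g\|_2)$ (see~\cite{Stein}). The same bound holds with squares in place of discs.

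\subsection{A map with prescribed fibers}

The next lemma combines the existence of power diagrams with prescribed areas~\cite{AHA} with Moreau's proximal map~\cite{Moreau}. Adding the identity to a monotone transport map is also the idea behind McCann's displacement interpolation~\cite{McCann}. We include the short proof.

\begin{lemma}\label{lem:transport}
Let $K$ be a convex body, let $z_1,\dots,z_m$ be distinct points, and let $\alpha_1,\dots,\alpha_m$ be positive numbers with sum at most $|K|$. There is a $1$-Lipschitz surjection $f:\R^2\to\R^2$ such that:
\begin{enumerate}[label=(\alph*)]
\item $f^{-1}(z)\subseteq z+K$ for every $z$.
\item Each $f^{-1}(z_i)$ is a convex body of area at least $\alpha_i$.
\item The preimage of every connected open set is path-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\sum\alpha_i=|K|$. For $c\in\R^m$, let $\psi_c(x)=\max_i(\langle x,z_i\rangle-c_i)$, and let $K_i$ be the convex set of points of $K$ at which the $i$th term attains the maximum. The function $c\mapsto\int_K\psi_c+\sum\alpha_ic_i$ is unchanged when a constant is added to all the $c_i$, and it tends to infinity with $\max c_i-\min c_i$. Thus, it has a minimizer $c$. Its partial derivatives are $\alpha_i-|K_i|$, so $|K_i|=\alpha_i$ for this $c$.

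Let $F(z)$ be the set of maximizers of $\langle x,z\rangle-\psi_c(x)$ over $x\in K$. It is non-empty, compact and convex, and $F(z_i)=K_i$. If $x\in F(z)$ and $x'\in F(z')$, then adding the two optimality inequalities gives $\langle x-x',z-z'\rangle\geq0$, whence
\[|(z+x)-(z'+x')|\geq|z-z'|.\]
In particular, the sets $z+F(z)$ are disjoint. They also cover the plane: given $w$, the point $x\in K$ that minimizes $\frac12|w-x|^2+\psi_c(x)$ belongs to $F(w-x)$ by first-order optimality. Define $f$ to equal $z$ on $z+F(z)$. This is a $1$-Lipschitz surjection satisfying (a) and (b).

By (a), $f$ is proper, and hence closed. Under a closed continuous surjection with connected fibers, connected sets have connected preimages. Connected open subsets of the plane are path-connected, so (c) follows.
\end{proof}

\section{Laying out planar graphs}\label{sec:planar}

\subsection{Subdividing the drawing}

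For a square $Q$, let $s(Q)$ be its side length and let $\Gamma(Q)$ be the union of the boundaries of its four quarters. A \textit{quadtree} consists of a \textit{root} square and all the squares obtained from it by repeated quartering, down to some fixed depth. The smallest squares are the \textit{leaves}. Given a function $b$ on a quadtree, we write
\[y(Q)=\max\left\{1,\ \max_{P\supseteq Q}\ b(P)\frac{s(Q)}{s(P)}\right\},\]
where $P$ ranges over the quadtree. Thus, $y$ halves in each generation, except where $b$ or the constant $1$ is larger.

\begin{theorem}\label{thm:quadtree}
Let $G$ be an $n$-vertex planar graph of maximum degree at most $4$. There are a straight-line drawing of $G$, a quadtree whose root contains the drawing, and a function $b$ on the quadtree with values in $\{0\}\cup[1,\infty)$, such that:
\begin{enumerate}[label=(\Roman*)]
\item No vertex lies on the boundary of a square of the quadtree, and no edge contains a corner of one.
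\item Every leaf $Q$ has $y(Q)=1$ and contains at most one vertex. If it contains one, then $b(Q)=1$.
\item For every square $Q$ of the quadtree, at most $96y(Q)$ edges meet $\Gamma(Q)$.
\item $\sum_Qb(Q)^2=O(n)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the discs $D_v$ from Theorem~\ref{thm:koebe} and place the vertices at their centers. Every edge is then covered by the discs of its ends. Let $r_v$ be the radius of $D_v$, let $D'_v$ be the concentric disc of radius $2r_v$, and set $\rho=\sum_vr_v^{-1}\mathbf 1_{D'_v}$. A well-known duality argument (cf.~\cite{Bojarski}) bounds the norm of $\rho$. For $g\geq0$, since the $D_v$ have disjoint interiors,
\[\int\rho g\leq4\sum_vr_v^{-1}\int_{D_v}Mg\leq4\sqrt{\pi n}\,\|Mg\|_2.\]
Hence, $\|\rho\|_2^2=O(n)$.

For a square $Q$, let $\xi(Q)$ be the average of $\rho$ over $\Gamma(Q)$ with respect to length, and let $\bar\rho(Q)$ be its average over $Q$. Fewer than $12$ discs $D_v$ of radius at least $s(Q)/2$ meet $Q$, because each contains a disc of radius $s(Q)/2$ inside the concentric square of side $3s(Q)$. If a smaller disc $D_v$ meets $\Gamma(Q)$, then $\Gamma(Q)\cap D'_v$ has length at least $r_v$, so $v$ contributes at least $1$ to $\int_{\Gamma(Q)}\rho=6s(Q)\xi(Q)$. Therefore,
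\begin{equation}\label{eq:count}
\text{at most }24s(Q)\xi(Q)+48\text{ edges meet }\Gamma(Q).
\end{equation}

\begin{claim}
There is a square $Q_0$ containing the drawing whose dyadic subsquares satisfy (I), and such that the function $\xi^*(x)=\sup_{Q\ni x}\xi(Q)$, with $Q$ ranging over these subsquares, satisfies $\int_{Q_0}(\xi^*)^2=O(n)$.
\end{claim}

\begin{proof}
We use the square function argument for lacunary maximal operators (see~\cite{DR}). Let $\sigma$ be the uniform probability measure on $\Gamma([0,1]^2)$ minus the one on $[0,1]^2$. It has total mass $0$, so $|\hat\sigma(\omega)|=O(|\omega|)$. Both measures are averages of uniform measures on axis-parallel unit segments, so we also have
\[|\hat\sigma(\omega)|=O\big(\min\{1,|\omega_1|^{-1}\}+\min\{1,|\omega_2|^{-1}\}\big).\]
It follows that the average of $|\hat\sigma|^2$ over the circle of radius $t$ about the origin is $O(\min\{t^2,t^{-1}\})$.

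Take a grid of squares of a large side $S$, and apply a uniformly random rotation and translation to it. For $s\in\{S,S/2,S/4,\dots\}$, the dyadic subsquares of side $s$ form a uniformly rotated and translated grid. The difference $\xi(Q)-\bar\rho(Q)$ is the value, at a corner of $Q$, of the convolution of $\rho$ with a scaled and rotated copy of $\sigma$. Averaging over the translation, applying Plancherel's theorem, and then averaging over the rotation, we get
\[\mathbb E\sum_{s(Q)=s}|Q|\,(\xi(Q)-\bar\rho(Q))^2=O\left(\int|\hat\rho(\omega)|^2\min\{(s|\omega|)^2,(s|\omega|)^{-1}\}\,d\omega\right).\]
The sum of the right hand side over all $s$ is $O(\|\rho\|_2^2)=O(n)$. By Markov's inequality, $\sum_Q|Q|(\xi(Q)-\bar\rho(Q))^2=O(n)$ with probability at least $3/4$. If $S$ is large, then the drawing lies in a single square $Q_0$ of side $S$ with probability at least $3/4$, and (I) holds almost surely. Fix an outcome with all three properties. Since
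\[\xi^*(x)\leq\sup_{Q\ni x}\bar\rho(Q)+\Big(\sum_{Q\ni x}(\xi(Q)-\bar\rho(Q))^2\Big)^{1/2},\]
the claim follows from the maximal theorem.
\end{proof}

Take $Q_0$ as the root, and choose the depth so that every leaf contains at most one vertex and has side less than $1/\sup\rho$. We define \textit{peaks} from the top down. The root is a peak, and another square $Q$ is a peak if $\xi(Q)>2\xi(P)$, where $P$ is the smallest peak that strictly contains $Q$. Set $b(P)=s(P)\xi(P)$ if $P$ is a peak and this number is at least $1$. Set $b(P)=1$ if $P$ is a leaf containing a vertex, and $b(P)=0$ in all remaining cases. Property (II) holds by the choice of the depth.

If $P$ is the smallest peak containing $Q$, then $\xi(Q)\leq2\xi(P)$ and $s(Q)\xi(P)\leq y(Q)$, so (III) follows from~\eqref{eq:count}. Finally, $\xi$ more than doubles along the chain of peaks that contain a given point. Thus,
\[\sum_{P\text{ peak}}\xi(P)^2|P|\leq\frac43\int_{Q_0}(\xi^*)^2=O(n),\]
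and the leaves add at most $n$ to $\sum b^2$. This proves (IV).
\end{proof}

For the rest of this section, we fix $G=(V,E)$ together with the objects given by Theorem~\ref{thm:quadtree}. A \textit{region} $X$ is specified by a square $Q$ of the quadtree, its \textit{top}, and possibly a smaller square $H\subset Q$ of the quadtree, its \textit{hole}.\footnote{Boxes with one hole are also the cells of the balanced box-decomposition trees of Arya et al.~\cite{Arya}.} The \textit{nodes} of $X$ are the squares of the quadtree that are contained in $Q$ but not in $H$. We write $P\in X$ if $P$ is a node of $X$, and $V(X)$ for the set of vertices in $Q\setminus H$.

The parent of $H$ is a node of $X$. By (III), if all nodes of $X$ satisfy $y\leq t$, then at most $192t$ edges meet $\partial Q\cup\partial H$. In particular, $V(X)$ then has at most $192t$ boundary edges.

\begin{lemma}\label{lem:split}
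Let $X$ be a region with top $Q$ and let $t,W\geq1$. Give the nodes of $X$ non-negative weights with total $w$, so that every leaf has weight at most $W$. Then the leaves of $X$ can be covered by
\[O\bigg(1+\frac wW+\frac{y(Q)^2}{t^2}+\sum_{P\in X,\ b(P)>t}\frac{b(P)^2}{t^2}\bigg)\]
regions with disjoint sets of nodes, all taken from $X$, each of which has weight at most $W$ and no node with $y>t$.
\end{lemma}

\begin{proof}
View $X$ as a rooted tree. Working upwards, mark a node if its subtree, after deleting the subtrees of previously marked nodes, has weight greater than $W$. This marks at most $w/W$ nodes, and every component formed by unmarked nodes has weight at most $W$.

Next, mark all nodes $R$ with $y(R)>t$. Such a node satisfies $y(Q)s(R)/s(Q)>t$, or else $b(P)s(R)/s(P)>t$ for some $P\in X$ containing $R$. For given $P$ and $c$, the number of squares $R\subseteq P$ with $c\,s(R)/s(P)>t$ is less than $2(c/t)^2$, and it is $0$ if $c\leq t$. Hence, the number of new marks is within the stated bound. Finally, mark the parent of the hole, if there is one, and close the marked set under lowest common ancestors. The closure at most doubles its size.

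No leaf has been marked. If there are $z$ marked nodes, then the unmarked ones form at most $4z+1$ components. At most one marked node has its parent in any given component, since the lowest common ancestor of two such nodes would be marked and would lie in the component. The hole of $X$ does not have its parent in any component. Each component is therefore a region.
\end{proof}

\subsection{Flexible sets}

The cells produced by Lemma~\ref{lem:transport} can be very thin, so our induction has to allow all convex shapes. Set $\kappa=140$. We call a non-empty set $A\subseteq V$ \textit{$(a,\beta)$-flexible} if, for every convex body $K$ of area at least $a^2$, we can choose a point $p_v\in K^\beta$ for each $v\in A$ and a wire $W_e$ for each edge $e$ with an end in $A$, so that:
\begin{enumerate}[label=(F\arabic*)]
\item $W_e$ is path-connected, and contains $p_v$ for each end $v$ of $e$ that lies in $A$.
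\item $W_e\subseteq K^\beta$ if both ends of $e$ lie in $A$, and $W_e$ is unbounded otherwise.
\item Every unit disc meets at most $5\kappa$ wires, and at most $\kappa$ if it is not contained in $K^\beta$.
\end{enumerate}
We refer to $\beta$ as the \textit{margin}. Flexibility is preserved when $a$ or $\beta$ increases. A single vertex is $(1,0)$-flexible, with rays as wires.

We need two ways of combining flexible sets. The first one costs area, but hardly increases the margin when there are few boundary edges.

\begin{lemma}\label{lem:slices}
Let $A_1,\dots,A_m$ be disjoint sets such that $A_i$ is $(a_i,\beta)$-flexible, with $a_i>0$. Suppose that at most $d$ edges are boundary edges of some $A_i$, and let $r=\beta+3d+2$. Then $A=\bigcup A_i$ is $\big((\sum a_i^2)^{1/2}+3mr,\ r\big)$-flexible.
\end{lemma}

\begin{proof}
Let $K$ be a convex body with $\sqrt{|K|}\geq(\sum a_i^2)^{1/2}+3mr$, so that $|K|\geq\sum a_i^2+3mr\sqrt{|K|}$. Fix a diameter of $K$. A chord of length $c$ perpendicular to it spans, together with the ends of the diameter, a quadrilateral of area at least $c^2/2$. Thus, $c\leq\sqrt{2|K|}$, and a strip of width $2r$ perpendicular to the diameter covers at most $3r\sqrt{|K|}$ of the area of $K$. Sweeping along the diameter, we can therefore cut out slices $K_1,\dots,K_m$ of $K$ with $|K_i|=a_i^2$, at mutual distances at least $2r$. Choose points and wires for $A_i$ with respect to $K_i$.

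Number the boundary edges of the sets $A_i$, and give the $t$th of them the radius $r_e=\beta+3t$. If such an edge $e$ has an end $v\in A_i$, then follow a path from $p_v$ within the old wire until it first meets the closed curve $\partial K_i^{r_e}$. The new wire of $e$ consists of this path and this curve, for each of its ends in $A$, together with $\partial K^{r_e}$. It is path-connected. Indeed, $K_i$ contains a point of $\partial K$, and moving from that point by $r_e$ along an outer normal of $K$ leads to a point of $\partial K_i^{r_e}\cap\partial K^{r_e}$.

If $e$ is a boundary edge of $A$, then we also add a ray to its wire. Take the horizontal line at height $3t$ above a fixed point of $K$. It meets $K^{r_e}$, and we use the part of it to the right of this set, including the starting point. Edges inside a set $A_i$ keep their wires. Properties (F1) and (F2) are clear.

The sets $K_i^{r-2}$ are at mutual distances at least $4$, so a unit disc $D$ meets at most one of them. Also, $D$ meets at most one of the curves around each $K_i$, at most one of the curves around $K$, and at most one ray. If $D\subseteq K_i^\beta$ for some $i$, then $D$ only meets what remains of the old wires of $A_i$, and there are at most $5\kappa$ of those. Otherwise, $D$ meets at most $\kappa+3$ wires. If $D\not\subseteq K^r$, then $D$ misses $K^{r-2}$ and can only meet a ray. This proves (F3).
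\end{proof}

The second way costs no area at all, regardless of the number of sets. Consider a subdivision of a square into finitely many dyadic subsquares, called \textit{tiles}. Two tiles are \textit{adjacent} if they share a segment, and a \textit{route} is a set of tiles that is connected under adjacency.

\begin{lemma}\label{lem:tiles}
Let a square $S$ of side $L$ be subdivided into tiles whose sides are powers of $2$ and at least $16$. Let $A$ be a disjoint union of sets $A_T$, one for each tile $T$, where each non-empty $A_T$ is $(a_T,s(T)/8)$-flexible with $a_T>0$. Suppose that every boundary edge $e$ of some $A_T$ has been assigned a route, so that:
\begin{enumerate}[label=(\roman*)]
\item The route contains every tile $T$ for which $e$ has an end in $A_T$.
\item If $e$ is a boundary edge of $A$, then the route contains a tile with a side on $\partial S$.
\item Every tile $T$ belongs to the routes of at most $s(T)/8$ edges.
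\end{enumerate}
Then $A$ is $\big((\sum a_T^2)^{1/2},\ L\big)$-flexible, where the sum is over the non-empty sets $A_T$.
\end{lemma}

\begin{proof}
Center $S$ at the origin, with its sides parallel to the axes, and let $z_T$ be the center of $T$. We first draw a blueprint. In each tile $T$, give the edges whose routes contain $T$ distinct integers between $1$ and $s(T)/8$. If $e$ receives $t$, then its \textit{frame} in $T$ consists of the four chords of $T$ that are parallel to the sides and at distance $t$ from them.

Let $B_e$ be the union of the frames of $e$, with the following additions. Whenever $T$ and $T'$ are adjacent tiles of the route and $s(T)\leq s(T')$, prolong the two chords of the frame in $T$ that point towards $T'$ by $s(T')/8$. They then meet the frame in $T'$. If $e$ is a boundary edge of $A$, also prolong a chord in a tile as in (ii) to a ray that leaves $S$. Each $B_e$ is connected, and is at distance at least $3s(T)/8$ from $z_T$ for every tile $T$.

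The sets $B_e$ run along the lines of the integer grid. Within a tile, each line is used by at most three edges: one for its frame, and one for a prolongation from either side. Outside $S$, each line is used by at most two. A disc of radius $2$ meets at most four tiles and ten lines, so it meets at most $\kappa$ of the sets $B_e$. Let $U_e$ be the open $1$-neighborhood of $B_e$. Every unit disc meets at most $\kappa$ of the sets $U_e$.

Now let $K$ be a convex body with $|K|\geq\sum a_T^2$. Apply Lemma~\ref{lem:transport} to the points $z_T$ with $A_T\neq\emptyset$ and the numbers $a_T^2$, and let $f$ be the resulting map. Choose points and wires for $A_T$ with respect to the convex body $K_T=f^{-1}(z_T)$, and write $S_T=K_T^{s(T)/8}$. As $f$ is $1$-Lipschitz, $f(S_T)$ lies within distance $s(T)/8$ of $z_T$. In particular, it misses all the sets $U_e$ and all the other tiles.

Edges inside a set $A_T$ keep their wires. If $e$ is a boundary edge of $A_T$ with end $v\in A_T$, then its old wire is unbounded, and so is the image of this wire under $f$. Follow a path from $p_v$ within the old wire until its image first meets the frame of $e$ in $T$. The new wire of $e$ is the union of $f^{-1}(U_e)$ with these paths, one for each end of $e$ in $A$. It is path-connected by part (c) of Lemma~\ref{lem:transport}, which gives (F1).

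Everything that we retained from the wires of $A_T$ is mapped into $T$ by $f$. Since $L/\sqrt2+1\leq L-2$, part (a) of Lemma~\ref{lem:transport} shows that the preimage of the $1$-neighborhood of $S$ is contained in $K^{L-2}$. This set therefore contains the points $p_v$, the retained pieces, and the wires of all edges with both ends in $A$. The remaining wires are unbounded, so (F2) holds.

Finally, let $D$ be a unit disc. Its image lies in a unit disc, so $D$ meets at most $\kappa$ of the sets $f^{-1}(U_e)$, and it meets retained pieces from at most four tiles. If $D\subseteq S_T$ for some $T$, then $D$ only meets pieces retained from $A_T$, and hence at most $5\kappa$ wires. Otherwise, each of the four tiles contributes at most $\kappa$ wires, and the total is again at most $5\kappa$. If $D\not\subseteq K^L$, then $D$ misses $K^{L-2}$ and meets no retained piece. This proves (F3).
\end{proof}

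\subsection{The layout}

We now alternate the two lemmas. The main result of this section is the following.

\begin{theorem}\label{thm:flexible}
If $n\geq2$, then $V$ is $\big(O(\sqrt{n\log n}),O(\sqrt n)\big)$-flexible.
\end{theorem}

\begin{proof}
For a region $X$ and an integer $i\geq0$, define
\[\phi(X)=\sum_{P\in X}b(P)^3\qquad\text{and}\qquad u_i(X)=2^{-i}\sum_{P\in X,\ b(P)\leq2^i}b(P)^3.\]
By (II), $|V(X)|\leq\phi(X)$. We say that $X$ has \textit{level} $j$, for an integer $j\geq0$, if $\phi(X)\leq8^j$ and its top $Q$ satisfies $y(Q)\leq2^j$. In that case, all nodes of $X$ satisfy $b\leq2^j$ and $y\leq2^j$. We say that $X$ is \textit{full} at level $j$ if, in addition, $\phi(X)>8^{j-1}$. A region that is full at level $j$ satisfies
\begin{equation}\label{eq:full}
u_j(X)=2^{-j}\phi(X)>4^j/8.
\end{equation}

Suppose that $X$ has level $j\geq4$, and apply Lemma~\ref{lem:split} with the weights $b^3$, $t=2^{j-4}$ and $W=t^3$. We have $\phi(X)/W\leq8^4$, $y(Q)/t\leq16$, and $\sum_{b(P)>t}(b(P)/t)^2\leq\phi(X)/t^3\leq8^4$. Hence, $X$ splits into at most $m_0$ regions of level $j-4$, where $m_0\geq8^3$ is an absolute constant. Fix a power of two $\Lambda\geq2000m_0$, and set
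\[a_j(X)=\sqrt{|V(X)|}+9m_0\Lambda\sum_{i=0}^j\sqrt{u_i(X)}.\]

\begin{claim}\label{cl:induction}
If $X$ is full at level $j$ and $V(X)\neq\emptyset$, then $V(X)$ is $(a_j(X),\Lambda2^j)$-flexible.
\end{claim}

\begin{proof}
We use induction on $j$. Note first that, by~\eqref{eq:full},
\begin{equation}\label{eq:cost}
3m_0\Lambda2^j\leq9m_0\Lambda\sqrt{u_j(X)}.
\end{equation}
If $j\leq3$, then $V(X)$ has at most $m_0$ elements. We apply Lemma~\ref{lem:slices} to the single vertices, with $\beta=0$ and $d=4m_0$, and conclude by~\eqref{eq:cost}.

Let $j\geq4$ and split $X$ into at most $m_0$ regions of level $j-4$. Consider one of them, $Y$, with $V(Y)\neq\emptyset$. Let $S$ be its top, and let $H$ be its hole if it has one. For a dyadic subsquare $R$ of $S$, define $\ell(R)$ by $2^{\ell(R)}=2^{j-4}s(R)/s(S)$. If $R\in Y$, let $Y_R$ be the region formed by the nodes of $Y$ contained in $R$.

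We subdivide $S$ into tiles. Starting from $R=S$, quarter a square $R$ whenever
\[R\in Y,\qquad|V(Y_R)|\geq2\qquad\text{and}\qquad\phi(Y_R)\leq8^{\ell(R)-1}.\]
Such a square is not a leaf, and it has $\ell(R)\geq2$. For every square $R\in Y$ produced in this way, $Y_R$ has level $\ell(R)$. This is true for $S$. If it is true for a square $R$ that gets quartered, then each quarter $R'\in Y$ satisfies $\phi(Y_{R'})\leq8^{\ell(R')}$ and
\[y(R')=\max\{1,\ b(R'),\ y(R)/2\}\leq2^{\ell(R')}.\]
For each final tile $T$, let $A_T=V(Y)\cap T$. Either $|A_T|\leq1$, or $Y_T$ is full at level $\ell(T)\leq j-4$. In both cases, a non-empty $A_T$ is $(a_{j-1}(Y_T),\Lambda2^{\ell(T)})$-flexible.

Next, we assign routes. To each boundary edge of a set $A_T$, we first give the tiles that it meets in the drawing. By (I), they form a route. At most $192\cdot2^{\ell(T)}$ edges meet the boundary of a tile $T$, as we see by applying (III) to the parent of $T$, or to $T$ itself if $T=S$.

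These routes satisfy (i) and (ii) of Lemma~\ref{lem:tiles}, except possibly for the edges that join $V(Y)$ to a vertex in $H$. The hole is never quartered, so it lies in a single tile $T_0$. The number $q$ of these edges is at most $192\cdot2^{\ell(T_0)}$. This was just shown if $T_0=H$, and otherwise it follows from (III) applied to the parent of $H$, which is a node of $Y_{T_0}$. Give each of them a horizontal ray that starts in $T_0$, with the rays spaced $s(T_0)/q$ apart and avoiding the corners of the tiles. Add the tiles met by the ray to the route of the edge. A tile $T$ is met by at most $q\,s(T)/s(T_0)+1\leq193\cdot2^{\ell(T)}$ rays. If $T$ lies on the route of an edge, then either the edge meets $\partial T$ or its ray meets $T$. Altogether, $T$ lies on at most $385\cdot2^{\ell(T)}\leq\Lambda2^{\ell(T)}$ routes.

Rescale the subdivision so that each tile $T$ has side $8\Lambda2^{\ell(T)}$. The square $S$ then has side $\Lambda2^{j-1}$, and Lemma~\ref{lem:tiles} shows that $V(Y)$ is
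\[\Big(\big(\textstyle\sum_Ta_{j-1}(Y_T)^2\big)^{1/2},\ \Lambda2^{j-1}\Big)\text{-flexible}.\]

We combine the non-empty sets $V(Y)$ using Lemma~\ref{lem:slices}. They have at most $d=192m_02^j$ boundary edges in total, so the new margin is $\Lambda2^{j-1}+3d+2\leq\Lambda2^j$. The regions $Y_T$, taken over all $Y$ and $T$, have disjoint sets of nodes, and both $|V(\cdot)|$ and $u_i(\cdot)$ are sums of non-negative terms over nodes. The triangle inequality in $\ell_2$ therefore gives
\[\Big(\sum_{Y,T}a_{j-1}(Y_T)^2\Big)^{1/2}\leq a_{j-1}(X).\]
Lemma~\ref{lem:slices} adds at most $3m_0\Lambda2^j$ to this quantity. By~\eqref{eq:cost}, the result is at most $a_j(X)$.
\end{proof}

Let $X$ be the whole quadtree, and let $J\geq0$ be the least integer with $\phi(X)\leq8^J$. At the root we have $y=\max\{1,b\}\leq2^J$, so $X$ is full at level $J$. By (IV), $\phi(X)\leq(\sum b^2)^{3/2}=O(n^{3/2})$, and hence $2^J=O(\sqrt n)$. Moreover,
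\[\sum_{i\geq0}u_i(X)=\sum_{P:\ b(P)>0}b(P)^3\sum_{i:\ 2^i\geq b(P)}2^{-i}\leq2\sum_Pb(P)^2=O(n).\]
The Cauchy--Schwarz inequality now yields $a_J(X)=O\big(\sqrt{(J+1)n}\big)=O(\sqrt{n\log n})$, and the theorem follows from Claim~\ref{cl:induction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:flexible} to a rectangle of height $h$ and width $Cn\log n/h$, where $C$ is a large constant. The set $V$ has no boundary edges, and both sides of the rectangle are at least $\sqrt n$. We thus obtain a wiring of congestion at most $5\kappa$ inside a rectangle of height $O(h)$ and width $O(n\log n/h)$. Lemma~\ref{lem:wiring} turns it into a layout.
\end{proof}

\section{Layout area and crossing numbers}\label{sec:crossings}

Applying Theorem~\ref{thm:flexible} to the planarization of an optimal drawing already gives $\area(G)=O(N\log N)$. For the sharper bound, we first pass to a coarse version of the drawing. The next lemma is a counterpart, for graphs of bounded degree, of the subdivision theorem in~\cite{SP}.

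\begin{lemma}\label{lem:cutting}
Let $G$ be an $n$-vertex graph of maximum degree at most $4$ and let $N=n+\crn(G)$. There are a drawing of $G$ inside a square and a subdivision of this square into $O(1+n^2/N)$ polygonal parts with connected interiors, each of which is met by $O(N/n)$ edges. No vertex lies on the boundary of a part, and no edge contains a corner of one.
\end{lemma}

\begin{proof}
In a drawing of $G$ with $\crn(G)$ crossings, adjacent edges do not cross and no two edges cross twice. Placing a new vertex at each crossing thus produces a simple planar graph with $N$ vertices and maximum degree at most $4$. Apply Theorem~\ref{thm:quadtree} to it. Each edge of $G$ is then represented by a polygonal path.

Let $\tau=N/n$. Give weight $1$ to the leaves that contain a vertex of $G$ and weight $0$ to all other squares. Lemma~\ref{lem:split}, applied to the whole quadtree with $t=W=\tau$, yields $O(1+n/\tau+N/\tau^2)=O(1+n^2/N)$ regions. For each of them, take the union of its leaves as a part. This is a square with at most one smaller dyadic square removed, so its interior is connected. At most $192\tau$ edges of $G$ meet its boundary, and at most $4\tau$ have an end in it.
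\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Only the upper bound requires proof. Let $\tau=N/n$, and take the subdivision from Lemma~\ref{lem:cutting}, with $m=O(1+n^2/N)$ parts. Join two parts if they share a segment. The resulting graph is planar, so it has $O(m)$ edges. In a plane drawing of it, replace each vertex by a path that picks up the incident edges one at a time, in their cyclic order. We get a planar graph with $O(m)$ vertices and maximum degree at most $3$. By Theorem~\ref{thm:flexible}, it has a wiring of congestion $O(1)$ in a square of side $O(\sqrt{m\log(m+1)})$. (If $m=1$, the wiring is a single point.)

For a part $Y$, let $Z_Y$ be the union of the points of its path and the wires of all edges with an end on that path. The sets $Z_Y$ are path-connected, those of adjacent parts intersect, and every unit disc meets $O(1)$ of them. Place each vertex of $G$ at a point of $Z_Y$, where $Y$ is the part containing it. As the wire of an edge of $G$, take the union of the sets $Z_Y$ over all parts $Y$ met by that edge. This is a wiring of $G$ with congestion $O(\tau)$, so Lemma~\ref{lem:wiring} gives
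\[\area(G)=O\big(\tau^2m\log(m+1)+n\big).\]
Since $G$ has at most $2n$ edges, $N\leq2n^2$. Consequently, $\tau^2m=O(N^2/n^2+N)=O(N)$ and $\log(m+1)=O(\log(2+n^2/N))$, as required.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
\item Our construction uses exact circle packings and power diagrams, and we have not analyzed its running time. We expect approximate versions of both to suffice for a polynomial-time algorithm.

\begin{problem}
Can a layout of area $O(n\log n)$ be computed in near-linear time for every planar graph of maximum degree at most $4$?
\end{problem}

\item The wires that we construct follow the boundaries of convex cells in arbitrary directions, so they may bend many times once they are moved to the grid.

\begin{problem}
Does Theorem~\ref{thm:main} remain true if every edge must have a bounded number of bends?
\end{problem}

\item The upper bound in Theorem~\ref{thm:general} is sharp when $N$ has order $n$, $n\log n$ or $n^2$. It would be interesting to have matching examples throughout the range $n\leq N\leq n^2$.
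\end{itemize}

\begin{thebibliography}{99}

\bibitem{Arya} S. Arya, D. M. Mount, N. S. Netanyahu, R. Silverman and A. Y. Wu. An optimal algorithm for approximate nearest neighbor searching in fixed dimensions. \textit{J. ACM} 45 (1998), 891--923.

\bibitem{AHA} F. Aurenhammer, F. Hoffmann and B. Aronov. Minkowski-type theorems and least-squares clustering. \textit{Algorithmica} 20 (1998), 61--76.

\bibitem{BL} S. N. Bhatt and F. T. Leighton. A framework for solving VLSI graph layout problems. \textit{J. Comput. System Sci.} 28 (1984), 300--343.

\bibitem{Bojarski} B. Bojarski. Remarks on Sobolev imbedding inequalities. In \textit{Complex Analysis, Joensuu 1987}, Lecture Notes in Math. 1351, Springer, 1988, 52--68.

\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia. Maximal and singular integral operators via Fourier transform estimates. \textit{Invent. Math.} 84 (1986), 541--561.

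\bibitem{EGS} G. Even, S. Guha and B. Schieber. Improved approximations of crossings in graph drawings and VLSI layout areas. \textit{SIAM J. Comput.} 32 (2002), 231--252.

\bibitem{Koebe} P. Koebe. Kontaktprobleme der konformen Abbildung. \textit{Ber. S\"achs. Akad. Wiss. Leipzig, Math.-Phys. Kl.} 88 (1936), 141--164.

\bibitem{Leighton} F. T. Leighton. New lower bound techniques for VLSI. \textit{Math. Systems Theory} 17 (1984), 47--70.

\bibitem{Leiserson} C. E. Leiserson. Area-efficient graph layouts (for VLSI). In \textit{Proc. 21st Symposium on Foundations of Computer Science}, 1980, 270--281.

\bibitem{McCann} R. J. McCann. A convexity principle for interacting gases. \textit{Adv. Math.} 128 (1997), 153--179.

\bibitem{MTTV} G. L. Miller, S.-H. Teng, W. Thurston and S. A. Vavasis. Separators for sphere-packings and nearest neighbor graphs. \textit{J. ACM} 44 (1997), 1--29.

\bibitem{Moreau} J.-J. Moreau. Proximit\'e et dualit\'e dans un espace hilbertien. \textit{Bull. Soc. Math. France} 93 (1965), 273--299.

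\bibitem{SP} O. Sol\'e-Pi. An algorithm for estimating the crossing number of dense graphs, and continuous analogs of the crossing and rectilinear crossing numbers. arXiv:2401.00665, 2024.

\bibitem{Stein} E. M. Stein. \textit{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{Thompson} C. D. Thompson. \textit{A Complexity Theory for VLSI}. PhD thesis, Carnegie Mellon University, 1980.

\bibitem{Valiant} L. G. Valiant. Universality considerations in VLSI circuits. \textit{IEEE Trans. Comput.} C-30 (1981), 135--140.

\bibitem{WT} D. R. Wood and J. A. Telle. Planar decompositions and the crossing number of graphs with an excluded minor. \textit{New York J. Math.} 13 (2007), 117--146.

\end{thebibliography}

\end{document}
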